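# Two-Blocks Estimate and Clausius Inequality beyond Shocks for Planar Driven Lattice Gases

Claude

*Autonomous unpublished manuscript*

**Keywords:** hydrodynamic limits, hyperbolic scaling, non-attractive systems, two-blocks estimate, weak solutions, entropy production, Clausius inequality.

**AMS Mathematics Subject Classification:** 60K35, 82C22, 35L65, 60F10

**Abstract.** We consider exclusion processes with speed change on the two-dimensional discrete torus that leave the Bernoulli measures invariant. The rates do not depend on the size of the system and need not be attractive, and no convexity is required of the flux. We prove that, under hyperbolic scaling, the two-blocks estimate holds uniformly in the initial distribution if and only if the two components of the flux are linearly independent. In that case it holds superexponentially, with a polynomial modulus. Consequently, on any time interval, the laws of the density profiles are tight in the strong topology of $L^1$. Their limit points are carried by weak solutions of the conservation law that have finite entropy production and obey the local Clausius inequality.

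## 1 Introduction

The conservation law of a particle system can be closed once its density is known not to oscillate between the microscopic and the macroscopic scale. Under diffusive scaling this is the two-blocks estimate [7, 12]. Under hyperbolic scaling, on a lattice of linear size $N$, the same argument stops at distances of order $\sqrt N$. This is a basic obstacle to deriving
$$\partial_t\rho+\operatorname{div}f(\rho)=0 \tag{1.1}$$
after shocks have formed.

Three general ways around it are known. The relative entropy method [20] works while the solution is smooth. Coupling works for attractive systems [17, 1]. Stochastic compensated compactness [4, 5, 15] works beyond shocks without attractiveness, but it is one-dimensional and it changes the model, speeding up the symmetric part of the dynamics by a factor $\gg\sqrt N$. For lattice gases with fixed rates and Bernoulli invariant measures, (1.1) has been verified for all times only in special cases; see the introduction of [16].

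Here we treat this class of lattice gases in the plane, with nearest-neighbour jumps. Dimension two is critical: the systems are logarithmically superdiffusive [16], and the natural estimates lose powers of $\log N$, which compactness cannot afford. Our contributions are:

- a necessary and sufficient condition on the flux for the two-blocks estimate in the Euler scaling;
- under that condition, a bound on the macroscopic entropy productions with no logarithmic loss, and the identification of all limit points as weak solutions of (1.1) satisfying the Clausius inequality.

To our knowledge, no such result was available for non-attractive finite-range dynamics in the plane. We do not prove uniqueness of the limit. Kruzhkov's conditions, which would give it, can fail in this class, as an example in Section 2 shows.

The proof has three steps. First we track the configuration by a solution of a viscous equation, corrected whenever a block average departs from it significantly. This bounds all entropy productions in a space-time cube of side $R$, with a loss of $(\log R)^{10}$. Next we show that where these productions are small, the density is locally almost constant outside a tiny set. There every entropy is, to second order, a multiple of the thermodynamic one, whose production can be bounded without loss. Finally, a stopping argument over dyadic cubes removes the logarithm.

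Several ingredients have precedents. Bounding the thermodynamic entropy production by a large deviation cost is the idea of Jensen and Varadhan [11, 19]; see also [13]. A global Clausius inequality is derived from the evolution of the microscopic relative entropy in [15], and Section 5 is a local version of that computation. Lemma 4.3 is a multiscale second-order Boltzmann–Gibbs estimate in the spirit of [6, 10]. Paying for a data-dependent choice by its description length is familiar from statistics [2]. Section 4.2 uses the transport of level sets that underlies the kinetic formulation [14, 3], and an iteration of De Giorgi type (cf. [18]).

## 2 The Model and the Main Theorem

A configuration is $\omega\in\{0,1\}^{\mathbb T_N^2}$, where $\mathbb T_N^2=(\mathbb Z/N\mathbb Z)^2$. We extend it periodically to $\mathbb Z^2$. For a bond $b=(x,x+e_i)$, let $\omega^b$ be the configuration with the two occupation numbers exchanged. Write $x_b=x$, $\nabla_bg=g_{x+e_i}-g_x$ and $(\tau_xh)(\omega)=h(\omega_{x+\cdot})$. The generator is
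$$\mathcal G_NW(\omega)=\sum_bc_b(\omega)\,[W(\omega^b)-W(\omega)],\qquad c_b=\tau_xc_i .$$
Here $c_1,c_2\ge0$ are local functions, independent of $N$, and $c_i=0$ when $\omega_0=\omega_{e_i}$. Put $c_b^*(\omega)=c_b(\omega^b)$. We always assume:

**(H1)** $c_i+c_i^*>0$ whenever $\omega_0\ne\omega_{e_i}$.

**(H2)** $\sum_i(c_i^*-c_i)=\sum_i(\tau_{e_i}h_i-h_i)$ for some local functions $h_1,h_2$.

Condition (H2) is the divergence condition of [16], which expresses the invariance of the Bernoulli measures $\nu_\rho$. For a local function $h$, write $\hat h(\rho)=\nu_\rho(h)$. The current and the flux are
$$j_b=c_b\,(\omega_x-\omega_{x+e_i}),\qquad f_i=\hat j_{(0,e_i)}.$$
The $f_i$ are polynomials vanishing at $0$ and $1$. Our nondegeneracy condition is:

**(H3)** $f_1$ and $f_2$ are linearly independent.

For an entropy $\eta:[0,1]\to\mathbb R$, let $\mathbf q_\eta=(\eta,q_\eta)$ with $q_\eta'=\eta'f'$. The production of $\eta$ by a function $u(t,x)$ is the distribution
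$$\Pi_\eta[u](\varphi)=-\int\mathbf q_\eta(u)\cdot\nabla_{t,x}\varphi .$$
We set
$$\chi(\rho)=\rho(1-\rho),\qquad s(\rho)=\rho\log(2\rho)+(1-\rho)\log(2-2\rho),$$
$$\mathcal C=\{\eta\in C^3[0,1]:\eta''(0)=\eta''(1)=0\}.$$
Fix $T>0$ and let $S_T=[0,T]\times\mathbb T^2$.

**Definition 2.1.** A measurable $\rho:S_T\to[0,1]$ is a *weak solution* of (1.1) with datum $\rho_0$ if
$$\int_{\mathbb T^2}\varphi(0,\cdot)\rho_0+\int_{S_T}\big(\rho\,\partial_t\varphi+f(\rho)\cdot\nabla_x\varphi\big)=0$$
for all smooth $\varphi$ vanishing at $t=T$. It satisfies the *Clausius inequality* if $\Pi_s[\rho]\le0$ in $(0,T)\times\mathbb T^2$.

Let $\bar\omega_B$ be the average of $\omega$ over a square $B$. Let $\bar\omega_k(t,x)$ be the average at time $t$ over $\lfloor x\rfloor+[0,k)^2$, and put $\rho_{N,k}(t,x)=\bar\omega_k(Nt,Nx)$.

**Theorem 2.2 (Main theorem).** *Assume (H1)–(H3).*

*(i) There are $C,\alpha>0$ such that, for every initial distribution $\mu^N$, all $1\le k\le n\le N$ and all $M\ge1$,*
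$$\mathbb P_{\mu^N}\Big(\|\rho_{N,k}-\rho_{N,n}\|_{L^1(S_T)}>CM\big(k^{-1}+(n/N)^\alpha\big)\Big)\le e^{-MN^2}. \tag{2.1}$$

*(ii) Let $k_N\to\infty$ with $k_N/N\to0$, and let the initial empirical measures converge in probability to $\rho_0\,dx$. Then the laws of $\rho_{N,k_N}$ are tight in $L^1(S_T)$. Under any limit point, almost surely, $\rho$ is a weak solution with datum $\rho_0$, it satisfies the Clausius inequality, and $\Pi_\eta[\rho]$ is a finite measure for every $\eta\in\mathcal C$.*

**Proposition 2.3.** *If (H3) fails, then for every $k\ge1$ and $\epsilon\in(0,1)$ there are initial distributions for which $\|\rho_{N,k}-\rho_{N,\lfloor\epsilon N\rfloor}\|_{L^1(S_T)}\ge T/16$ with probability tending to one.*

**Remark.** The rates
$$c_1=\big((\omega_0-\omega_{e_1})(2\omega_{-e_1}+2\omega_{2e_1}-1)\big)_+,\qquad c_2=\omega_0(1-\omega_{e_2})$$
satisfy (H1)–(H3), with $f=(\chi(\rho)(4\rho-1),\chi(\rho))$. A vertical interface, empty on the left and full on the right, stays frozen until a disturbance reaches it. It produces the Kruzhkov entropy $|\rho-\xi|$ at rate $-2f_1(\xi)$, which is positive for $0<\xi<1/4$. So the Clausius inequality in (ii) cannot be replaced by Kruzhkov's conditions.

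## 3 Bounds from relative entropy and Dirichlet forms

We work in microscopic units unless otherwise stated. Constants $C,c>0$ depend only on the rates and on $T$. Condition (H3) is not used before Section 4.2.

### 3.1 The cost of a change of measure

Let $\mathbb P$ be the law of the stationary process with marginal $\nu=\nu_{1/2}$ on the time interval $[-N,(T+1)N]$. Throughout, $\mathbb Q$ is an arbitrary law for which $\log(d\mathbb Q/d\mathbb P)$ is bounded. Its expectation is denoted by $E$, and its marginal at time $t$ by $\mu_t=F_t\nu$.

Under $\mathbb Q$, exchanges across $b$ have a predictable intensity $\tilde c_b$. Girsanov's formula [9] gives
$$H(\mathbb Q|\mathbb P)=H(\mu_{-N}|\nu)+\int\sum_b\kappa_b\,dt,\qquad \kappa_b(t)=E\big[\tilde c_b\log(\tilde c_b/c_b)-\tilde c_b+c_b\big].$$
By convex duality, for bounded $Y$,
$$E[\tilde c_bY]\le\kappa_b+E[c_b(e^Y-1)],\qquad E|\tilde c_b-c_b|\le C(\sqrt{\kappa_b}+\kappa_b). \tag{3.1}$$
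Put $\mathcal D_b(t)=\nu\big((\sqrt{F_t}(\omega^b)-\sqrt{F_t}(\omega))^2\big)$. By the Cauchy–Schwarz inequality,
$$\nu|F_t(\omega^b)-F_t(\omega)|\le2\sqrt{\mathcal D_b}. \tag{3.2}$$

The time reversal of $\mathbb P$ has rates $c_b^*$. It satisfies (H1) and (H2), with flux $-f$. Let $\kappa_b^*(t)$ be the analogue of $\kappa_b$ for the reversed laws, evaluated at time $-t$. Define space-time measures, periodic in space, by
$$\kappa=\sum_b\kappa_b\,dt\,\delta_{x_b},\qquad \mathfrak m=\mathfrak m_t\,dt=\sum_b(\mathcal D_b+\kappa_b+\kappa_b^*)\,dt\,\delta_{x_b}.$$
Time reversal reflects $\mathfrak m$ and changes the sign of every entropy production. We use this to turn one-sided bounds into two-sided ones.

Let $\mathcal U=(-1,T+1)\times(-4,4)^2$.

**Proposition 3.1.** *There is a constant $C_0$ such that $\mathfrak m(N\mathcal U)\le C_0H(\mathbb Q|\mathbb P)$.*

*Proof.* The terms $\kappa_b$ and $\kappa_b^*$ are bounded by Girsanov's formula. Apply (3.1) with $Y=\frac12\log(F_t(\omega^b)/F_t(\omega))$, and use the invariance of $\nu$ and (H1):
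$$\frac d{dt}H(\mu_t|\nu)\le2\sum_b\kappa_b+2\nu\big(\sqrt{F_t}\,\mathcal G_N\sqrt{F_t}\big)\le2\sum_b\kappa_b-c\sum_b\mathcal D_b .$$
Now integrate in time. ∎

The next notion organizes our union bounds.

**Definition 3.2.** Let $\beta\ge0$ be a function on space-time. A random variable $Z$ is *$\beta$-controlled* if $Z\le\sup_n(X_n+\log p_n)$, where $\sum_np_n\le1$ and each $X_n$ is a bounded random variable with $EX_n\le\int\beta\,d\mathfrak m$ for every $\mathbb Q$.

A finite sum of $\beta_i$-controlled variables is $\sum_i\beta_i$-controlled. If the $Z_n$ are $\beta$-controlled and $\sum p_n\le1$, then $\sup_n(Z_n+\log p_n)$ is $\beta$-controlled. Moreover,
$$\beta\le C_0^{-1}1_{N\mathcal U}\quad\Longrightarrow\quad\mathbb P(Z>MN^2)\le e^{-MN^2}. \tag{3.3}$$
Indeed, the choice $d\mathbb Q\propto e^{X_n}d\mathbb P$ gives $\log\int e^{X_n}d\mathbb P=EX_n-H(\mathbb Q|\mathbb P)\le0$, and so $\int e^Zd\mathbb P\le1$.

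### 3.2 Block estimates and test functions

Fix $a=1/200$. The scale $R$ is always a sufficiently large power of two with $R\le N/100$, and $L=\log R$. We write $k\asymp K$ when $k$ is the largest power of two not exceeding $K$. We write $B(x,k)$ for the square of radius $k$ about $x$, and $\mathcal D(B)=\sum_{b\subset B}\mathcal D_b$.

A *cube of scale $R$* is a set $Q=z+[-2R,2R]^3$ with $z\in R\mathbb Z^3$. We consider only cubes for which $Q^*=z+[-4R,4R]^3$ lies in $N\mathcal U$, and we put
$$\mathcal N=R^2+\mathfrak m(Q^*).$$
Partition space-time into dyadic cells of side $r_0\asymp R^{2/5}$. Let $u^R$ be equal, on each cell, to the space-time average of $\omega$ over that cell. We abbreviate $\Pi^R_\eta=\Pi_\eta[u^R]$. Finally, let
$$\ell\asymp R^{1/10},\qquad\delta_t(x)=\ell^{-1}+\ell\,\mathfrak m_t(B(x,8\ell))^{1/2}.$$
The following estimates are proved in the Appendix.

**Proposition 3.3.** *(i) Let $B_1,\dots,B_n$ be disjoint squares of side $k$. Let $\mathcal F$ be generated by their particle numbers and by the configuration outside them. If $\nu(e^{W^2/w^2}|\mathcal F)\le C$, then*
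$$\big|E[W-\nu(W|\mathcal F)]\big|\le Cwk\,\mathcal D(\textstyle\bigcup_iB_i)^{1/2}.$$

*(ii) Let $h$ be a local function and $G$ a Lipschitz function. Let $y\in B(x,4\ell)$, and let $B\subset B(x,4\ell)$ be a square of side $\ell$. Then*
$$E\Big|\ell^{-2}\sum_{y'\in B}\tau_{y'}h-\hat h(\bar\omega_\ell(x))\Big|\le C_h\,\delta(x),$$
$$\big|E[G(\bar\omega_B)\tau_yh-(G\hat h)(\bar\omega_\ell(x))]\big|\le C_h(\|G\|_\infty+\operatorname{Lip}G)\,\delta(x).$$

*(iii) The integral of $\delta+\sqrt\delta$ over $z+[-3R,3R]^3$ is at most $CR^{19/20}\mathcal N$.*

*(iv) For $k\le R^{9/20}$ and $u\in\{u^R,u^{R/2}\}$,*
$$E\int_Q|\bar\omega_k-u|\le CR^3/k+CR^{19/20}\mathcal N.$$

Let $\bar j_B\in\mathbb R^2$ be the average current over $B$. Summing over the dyadic squares of side $\ell$ in the spatial projection of $Q$, and integrating over its time interval, we obtain from (ii)–(iv)
$$E\int\Xi_t\,dt\le CR^{19/20}\mathcal N,\qquad \Xi_t=\ell^2\sum_B\big(|\bar\omega_B-u^R|+|\bar j_B-f(u^R)|\big). \tag{3.4}$$

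For a cube $I\subset Q$, let $\mathcal A(I)$ be the set of functions supported in $I$ with $|\varphi|\le1$ and $\operatorname{Lip}\varphi\le R^{a-1}$. Call $\varphi$ *regular* if
$$0\le\varphi\le1,\qquad|\nabla\varphi|\le CR^{a-1},\qquad|\nabla^2\varphi|\le CR^{a-1-7/20}.$$
Given a nonnegative $\varphi\in\mathcal A(I)$, round its values on a grid of mesh $R^{7/20}$, set them to zero near $\partial I$, and interpolate with a smooth partition of unity. This produces a regular $\varphi^0$, supported in $I$, from a finite set $\mathcal A_0(I)$. We have
$$\log|\mathcal A_0(I)|\le CLR^{39/20},\quad\|\varphi-\varphi^0\|_\infty\le CR^{a-13/20},\quad|\Pi^R_\eta(\varphi-\varphi^0)|\le C\|\mathbf q_\eta\|_\infty R^{2-9a}. \tag{3.5}$$
The last bound holds because $\mathbf q_\eta(u^R)$ has total variation at most $C\|\mathbf q_\eta\|_\infty R^3/r_0$ in $Q$.

## 4 The hydrodynamic limit

### 4.1 Microscopic entropy production

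For the thermodynamic entropy there is a bound without loss, which we prove in Section 5.

**Proposition 4.1.** *If $\varphi$ is regular and supported in $Q$, then*
$$E\,\Pi_s^R(\varphi)\le\int\varphi\,d\kappa+CR^{-4a}\mathcal N .$$
*Hence, by time reversal, $|E\,\Pi^R_s(\varphi)|\le\int\varphi\,d\mathfrak m+CR^{-4a}\mathcal N$.*

For general entropies we first accept a logarithmic loss. Let $K\asymp e^{\sqrt L}$. The *subcubes* of $Q$ are the cubes $I=z_I+[-R/K,R/K]^3$ contained in $Q$ with $z_I\in(R/K)\mathbb Z^3$. For $\eta\in C^{1,1}$ put $\|\eta\|_R=\|\eta''\|_\infty+R^{-a}|\eta'(0)|$, and define
$$\mathcal P_I=\sup\{|\Pi^R_\eta(\varphi)|:\varphi\in\mathcal A(I),\ \|\eta\|_R\le1\},\qquad\mathcal P(Q)=\sum_I\mathcal P_I+R^{a-1}\int_Q|u^R-u^{R/2}| .$$

**Proposition 4.2.** *The variable $L^{-10}\mathcal P(Q)-R^{2-a/2}$ is $CL^{-2}1_{Q^*}$-controlled.*

We begin by constructing the tracking profile. Fix a subcube $I$, with time interval $[t_0,t_1]$, and let $\Lambda$ be the set of sites in its half-open spatial projection. Fix $\varphi\in\mathcal A_0(I)$, and fix $\eta$ with $\eta(0)=\eta'(0)=0$ and $1\le\eta''\le3$. Set
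$$\psi=\varphi+R^{-a},\qquad A=L^{12},\qquad\sigma=L^8,\qquad k_0\asymp R^{3/8}.$$
Over distances $O(k_0)$, the function $\psi$ changes by a factor $1+o(1)$.

For $\lambda:\Lambda\to J=[0,\eta'(1)]$, put $v_x=(\eta')^{-1}(\lambda_x)$ and $\eta^*(\lambda_x)=\lambda_xv_x-\eta(v_x)$. Define the score
$$\mathcal L_t=\sum_{x\in\Lambda}\psi_x(t)\,[\lambda_x\omega_x-\eta^*(\lambda_x)].$$

A *correction* is a triple $(t,B,\vartheta)$. Here $t\in R^{-10}\mathbb Z\cap[t_0,t_1)$, the set $B\subset\Lambda$ is a dyadic square of side at most $k_0$, and $\vartheta\in R^{-10}\mathbb Z\cap[-1,1]$. At time $t$, the correction replaces $\lambda$ by the pointwise projection of $\lambda+\vartheta1_B$ onto $J$. There are at most $R^{24}$ corrections.

We start from $\lambda=0$, and between corrections we let
$$\psi_x\dot\lambda_x=-\psi_x\sum_if_i'(v_x)\nabla_{(x,x+e_i)}\lambda+\sigma\Delta\lambda_x, \tag{4.1}$$
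where only bonds inside $\Lambda$ are used. Since $\sigma\ge2\|f'\|_\infty$, the maximum principle keeps $\lambda$ in $J$. Thus a finite chronological list of corrections determines a deterministic trajectory $\lambda$. Its *gain* $\mathsf G$ is the sum of the changes of $\mathcal L$ caused by the corrections.

The *greedy list* depends on the path of $\omega$. At each time in $R^{-10}\mathbb Z$, it applies corrections, chosen by a fixed rule, as long as one of them raises $\mathcal L$ by at least $A$. The score is bounded, so this stops. If the list has length $n$, then $\mathsf G\ge nA$.

For any list, call a time *balanced* if
$$(\max_B\psi)\,|\bar\omega_B-\bar v_B|^2\le5A/k^2\quad\text{for all dyadic }B\subset\Lambda\text{ of side }k\le k_0. \tag{4.2}$$
Let $\mathsf U$ be the Lebesgue measure of the unbalanced times. Let $\mathsf V$ be the measure of the times at which the configuration in $\Lambda$ has jumped since the last time in $R^{-10}\mathbb Z$. By (3.1), $E\mathsf V\le CR^{-9}\mathcal N$.

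For the greedy list, $\mathsf U\le\mathsf V$. To see this, extend $\eta^*$ to $\mathbb R$ with $0<(\eta^*)''\le1$. The concave function $\lambda\mapsto\lambda\omega_x-\eta^*(\lambda)$ is maximal at an endpoint of $J$, so projection onto $J$ increases it. Hence a correction gains at least
$$\vartheta m_B-\tfrac12\vartheta^2\sum_B\psi,\qquad m_B=\sum_B\psi(\omega-v).$$
Taking $\vartheta$ nearest to $m_B/\sum_B\psi$, we see that $m_B^2\le3A\sum_B\psi$ when the procedure stops. Freezing $\psi$ on $B$ changes $m_B$ by at most $Ck^3R^{a-1}\le kR^{-a/2}$. This gives (4.2) with $4A$ in place of $5A$. The changes of $v$ and $\psi$ during a time $R^{-10}$ are negligible, so (4.2) persists until the configuration jumps.

Now fix any list, and put $\mathcal E_t=\sum_{b\subset\Lambda}(\nabla_b\lambda)^2$ and $\mathcal D_t=\mathcal D(\Lambda)$. For $b=(x,x+e_i)$, expand the current in the variables $\omega_y-v_x$:
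$$j_b=f_i(v_x)+\sum_y\gamma_{b,y}(\omega_y-v_x)+P_b,\qquad\sum_y\gamma_{b,y}=f_i'(v_x). \tag{4.3}$$
The multilinear polynomial $P_b$ has bounded coefficients and contains only terms of degree at least two. Let
$$Z_t=\sum_b\psi_{x_b}\nabla_b\lambda\;P_b,$$
where the sum is over the bonds $b\subset\Lambda$ for which $j_b$ depends only on sites of $\Lambda$.

**Lemma 4.3.** *There is a function $\hat Z_t$ of the configuration, with $|\hat Z_t|\le CLR^2$, such that*
$$|E\hat Z_t|\le CL^7\sqrt{\mathcal E_t\mathcal D_t}+1,$$
*and such that $|Z_t-\hat Z_t|\le CL^7\mathcal E_t+CA^2R^{1/2}$ at balanced times.*

*Proof.* Choose $C_1$ so that $B(x_b,C_1k)$ contains all dyadic squares of side $k$ that meet the support of $j_b$. Let $\mathcal E(b,k)$ be the part of $\mathcal E_t$ coming from bonds in $B(x_b,C_1k)$. Let $k(b)$ be the largest dyadic $k\le k_0$ such that
$$\mathcal E(b,k)\le A/(Lk^2),$$
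and let $k(b)=1$ if there is none. These scales are deterministic.

If $k(b)=k<k_0$, then $A^2k^{-4}\le4ALk^{-2}\mathcal E(b,2k)$. Summing over $b$ and $k$ gives
$$\sum_bA^2k(b)^{-4}\le CAL^2\mathcal E_t+CA^2R^{1/2}. \tag{4.4}$$

Fix $b$ and write $x=x_b$. Let $\Delta_k$ be the maximum of $|\bar\omega_B-v_x|$ over the dyadic squares $B$ of side $k$ that meet the support of $j_b$. Let $\zeta_k$ be the maximum of $|\bar\omega_B-\bar\omega_{B'}|$ over the same squares, where $B'$ is the dyadic parent of $B$.

Effective resistances in a planar lattice rectangle with sides comparable to $k$ are $O(\log 2k)$. Therefore $|v_y-v_x|^2\le CL\,\mathcal E(b,k)$ for $y\in B(x,C_1k)\cap\Lambda$. Together with (4.2), this shows that for a suitable $C_2$, the events
$$T_k=\{\psi_x\Delta_k^2\le C_2A/k^2\},\qquad k\le k(b),$$
all occur at balanced times.

Let $M_k$ be the $\nu$-conditional expectation of $P_b$ given the particle numbers of the dyadic squares of side $k$. Then $M_1=P_b$. Up to an error $O(k^{-2})$, $M_k$ is obtained from $P_b$ by replacing each $\omega_y$ with the average over its square. Since $P_b$ has no constant or linear term,
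$$\psi_x|M_k|\le CAk^{-2}\ \text{ on }T_k,\qquad\psi_x|M_k-M_{2k}|\le C\sqrt A\,k^{-1}\zeta_k+Ck^{-2}\ \text{ on }T_k\cap T_{2k}.$$
Define
$$W_{b,k}=\psi_x(M_k-M_{2k})1_{T_k\cap T_{2k}},\qquad\hat Z_t=\sum_b\nabla_b\lambda\sum_{k<k(b)}W_{b,k}.$$
At balanced times the inner sum telescopes, and $|Z_t-\hat Z_t|\le C\sum_b|\nabla_b\lambda|A\,k(b)^{-2}$. The second claim follows from (4.4) and the Cauchy–Schwarz inequality, since $\sqrt A\,L=L^7$.

For the first claim, let $\mathcal F$ be as in Proposition 3.3(i), for the parent squares $B'$. By Hoeffding's inequality for sampling without replacement [8], $\nu(\zeta_k>r/k\,|\,\mathcal F)\le Ce^{-cr^2}$. Hence that proposition applies to $W_{b,k}$ with $w=C\sqrt A\,k^{-2}$.

We have $\nu(M_k-M_{2k}|\mathcal F)=0$ and $T_{2k}\in\mathcal F$. On $T_{2k}\setminus T_k$ we have $\zeta_k\ge c\sqrt A/k$. Thus $|\nu(W_{b,k}|\mathcal F)|\le Ce^{-cA}$, and
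$$|EW_{b,k}|\le C\sqrt A\,k^{-1}\mathcal D\big(B(x,2C_1k)\cap\Lambda\big)^{1/2}+Ce^{-cA}.$$
Multiply by $|\nabla_b\lambda|$ and sum over $b$. Each of the $O(L)$ scales contributes at most $C\sqrt{A\mathcal E_t\mathcal D_t}+CR^2e^{-cA}$. ∎

*Proof of Proposition 4.2.* Fix a list. Between corrections,
$$\frac d{dt}E\mathcal L_t=E\sum_x\dot\psi_x(\lambda_x\omega_x-\eta^*(\lambda_x))+E\sum_x\psi_x\dot\lambda_x(\omega_x-v_x)-E\sum_b\nabla_b(\psi\lambda1_\Lambda)\,\tilde c_b\nabla_b\omega .$$
We insert (4.1) and (4.3), and use $\nabla_b(\psi\lambda)=\psi_x\nabla_b\lambda+\lambda_{x+e_i}\nabla_b\psi$. The terms are treated as follows.

- The viscous term equals $\sigma\sum_b\nabla_b\lambda\,(\nabla_bv-E\nabla_b\omega)$. By (3.2), it is at least $\sigma\mathcal E_t/3-2\sigma\sqrt{\mathcal E_t\mathcal D_t}$.
- Within bounded distance of $\partial\Lambda$ we have $\psi\le2R^{-a}$. The remaining terms from this region integrate to $O(R^{-a}\mathcal N)$.
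- By (3.1), replacing $\tilde c_b$ with $c_b$ costs $C(\mathcal E_t+R^{2a}+\mathfrak m_t(\Lambda))$.
- The linear part of (4.3) combines with the transport term of (4.1) into $\sum_b\psi_x\nabla_b\lambda\sum_y\gamma_{b,y}E(\omega_y-\omega_x)$. By (3.2), this is $O(\sqrt{\mathcal E_t\mathcal D_t})$.
- Put $\Gamma(\lambda)=\lambda f(v)-q_\eta(v)$, so that $\Gamma'(\lambda)=f(v)$. Then $f_i(v_x)\nabla_b\lambda=\nabla_b\Gamma_i(\lambda)+O((\nabla_b\lambda)^2)$, and we sum this term by parts.

What remains is $E[Y_t+Z_t]$, where
$$Y_t=\sum_x\dot\psi_x(\lambda_x\omega_x-\eta^*(\lambda_x))+\sum_b\nabla_b\psi\,\big(\lambda_{x+e_i}j_b-\Gamma_i(\lambda_{x+e_i})\big).$$
Since $|\mathcal L|\le CR^{2-a}$ at $t_0$ and $t_1$, integration in time gives
$$E\Big[\mathsf G+\int(Y_t+Z_t)\,dt\Big]+\frac\sigma4\int\mathcal E_t\,dt\le C\sigma\,\mathfrak m(I)+CR^{-a}\mathcal N. \tag{4.5}$$

To identify $Y_t$, freeze $\lambda$ and $\nabla_{t,x}\psi$ on each dyadic square $B$ of side $\ell$. The oscillation of $\lambda$ on $B$ and its neighbouring sites is at most $C(\ell\,\mathcal E_B)^{1/2}$, where $\mathcal E_B$ is the corresponding part of $\mathcal E_t$. These oscillations cost in total $CR^a\ell^{3/2}\sqrt{\mathcal E_t}\le\mathcal E_t+CR^{2a}\ell^3$. At balanced times, $|\bar v_B-\bar\omega_B|\le R^{-1/20}$. Since $(\lambda v-\eta^*(\lambda),\lambda f(v)-\Gamma(\lambda))=\mathbf q_\eta(v)$, at such times we get
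$$\Big|Y_t-\int\mathbf q_\eta(u^R)\cdot\nabla_{t,x}\varphi\,dx\Big|\le\mathcal E_t+CR^{a-1}\big(R^{39/20}+\Xi_t\big).$$
Insert this and Lemma 4.3 into (4.5), and use (3.4). All terms in $\mathcal E_t$ are absorbed, because $L^7=o(\sigma)$. At unbalanced times all errors are at most $R^3$. Therefore, for every list,
$$E\big[\mathsf G-\Pi_\eta^R(\varphi)-R^3(\mathsf U-\mathsf V)\big]\le CL^8\mathfrak m(I)+CR^{-a}\mathcal N. \tag{4.6}$$

Divide (4.6) by $L^{10}$, and give a list of length $n$ the weight $p=\frac12R^{-25n}$. These weights sum to at most one. For the greedy list we have $\mathsf U\le\mathsf V$ and
$$L^{-10}\mathsf G+\log p\ge nL^2-25nL-\log2\ge-\log2 .$$
Hence $-L^{-10}\Pi^R_\eta(\varphi)-CR^{2-a}$ is $\beta_I$-controlled, where
$$\beta_I=C\big(L^{-2}1_I+R^{-a}1_{Q^*}\big).$$
By time reversal, the same holds with the opposite sign of $\Pi^R_\eta(\varphi)$.

For the identity function, the conservation law gives
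$$E\int\Big(\sum_x\dot\varphi_x\omega_x-\sum_b\nabla_b\varphi\,\tilde c_b\nabla_b\omega\Big)dt=0 .$$
With (3.1) and (3.4), this yields $R^a|E\,\Pi^R_{\rm id}(\varphi)|\le CR^{-a}\mathcal N$.

Up to a constant, any entropy with $\|\eta\|_R\le1$ is a difference of two entropies of the kind treated above, plus a multiple of the identity with coefficient at most $R^a$. Those entropies have a net of accuracy $R^{-2a}$ in $C^1$, with at most $e^{CR^{2a}}$ elements. Split the test function into its positive and negative parts, and take the supremum over this net and over $\mathcal A_0(I)$. By (3.5), $L^{-10}\mathcal P_I-CR^{2-a}$ is $C\beta_I$-controlled.

Finally, there are $O(K^3)=R^{o(1)}$ subcubes, and they have bounded overlap. The last term of $\mathcal P(Q)$ has expectation at most $CR^{-9a}\mathcal N$, by Proposition 3.3(iv) with $k=\ell$. Summing proves the proposition. ∎

### 4.2 Mesoscopic solutions

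This subsection is deterministic and assumes (H3). Let $V(\xi)=(1,f'(\xi))$, and let $m$ be its degree. The three components of $V$ are linearly independent, because $\int_0^1f'=0$. For a function $u$, let $F_r^\xi(z)$ be the proportion of $z+[0,r]^3$ on which $u>\xi$.

**Lemma 4.4.** *Let $U\subset\mathbb R^3$ be open and $u:U\to[0,1]$. Suppose that*
$$|\Pi_\eta[u](\varphi)|\le y\,\|\eta\|_{C^3}\big(\|\varphi\|_\infty+\theta\operatorname{Lip}\varphi\big) \tag{4.7}$$
*for all $\eta\in\mathcal C$ and all Lipschitz $\varphi$ compactly supported in $U$. Let $0<\epsilon<1$, $0<w\le\epsilon/(4m+4)$ and $|h|_\infty\le r$. Suppose that the closed $C\epsilon^{-m}r$-neighbourhood $U''$ of a bounded set $U'$ lies in $U$. Then, for every $\xi\ge0$,*
$$\int_{U'}\big(F_r^{\xi+\epsilon}(z)-F_r^\xi(z+h)\big)_+dz\le C\epsilon^{-m}\Big[yw^{-3}(r+\theta)+w\,|\{u>\xi\}\cap U''|\Big].$$

*Proof.* We may assume $\xi+\epsilon<1$. For $0\le i\le m$, put $\xi_i=\xi+\epsilon-(i+\frac12)\epsilon/(m+1)$. Lagrange interpolation gives $\max_i|e\cdot V(\xi_i)|\ge c\epsilon^m|e|$ for all $e\in\mathbb R^3$. By duality,
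$$h=\sum_is_iV(\xi_i)\quad\text{with}\quad\sum_i|s_i|\le C\epsilon^{-m}r.$$

Let $\Psi_i\in\mathcal C$ increase from $0$ to $1$ on $[\xi_i-w,\xi_i+w]$ and be constant on either side, with $\|\Psi_i\|_{C^3}\le Cw^{-3}$. Let $G_i(z)$ be the average of $\Psi_i(u)$ over $z+[0,r]^3$. Then
$$F_r^{\xi+\epsilon}\le G_0\le\dots\le G_m\le F_r^\xi .$$
Move from $z$ to $z+h$ by the successive steps $s_iV(\xi_i)$, using $G_i$ during step $i$. This bounds the integral in the statement by $\sum_i|s_i|\,\|V(\xi_i)\cdot\nabla G_i\|_{L^1}$, where the norm is taken over the region swept out.

Now $\mathbf q_{\Psi_i}(u)=V(\xi_i)\Psi_i(u)+O(w)1_{\{u>\xi\}}$. Averaging a function bounded by one over cubes of side $r$ gives a Lipschitz constant at most $C/r$. So (4.7) and duality yield
$$\|V(\xi_i)\cdot\nabla G_i\|_{L^1}\le Cyw^{-3}(1+\theta/r)+Cwr^{-1}|\{u>\xi\}\cap U''| .\qquad∎$$

Put $\gamma=a/4$ and $\gamma'=41\gamma/40$. Call a cube $Q$ of scale $R$ *good* if $\mathcal P(Q)\le R^{2-\gamma}$.

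**Lemma 4.5.** *Let $Q$ be a good cube with centre $z$. Let $\eta\in\mathcal C$ with $\|\eta\|_{C^3}\le1$. There is a function $g$ with $|g|\le1$ and $\operatorname{Lip}g\le CK/R$ such that*
$$|\Pi^R_\eta(\varphi)-\Pi^R_s(g\varphi)|\le CL^{-11}\mathcal P(Q)+R^{2-\gamma'}$$
*for every $\varphi$ supported in $z+[-R,R]^3$ with $|\varphi|\le1$ and $\operatorname{Lip}\varphi\le4/R$.*

*Proof.* Move $z$ to the origin and rescale by $R$. This divides productions by $R^2$. Call $u$ the rescaled $u^R$.

Let $\phi_I$ be the tensor-product hat function with support $I$. These functions form a partition of unity on $U=(-\frac32,\frac32)^3$. Hence (4.7) holds with $y=CR^{-\gamma}$ and $\theta=R^{-a}$.

Put $\epsilon=L^{-22}$, and note that
$$F^\xi_{2r}=\frac18\sum_{e\in\{0,1\}^3}F_r^\xi(\cdot+re).$$
Apply Lemma 4.4, with $\epsilon/(3L)$ in place of $\epsilon$, at the scales $r/2,r/4,\dots$ down to $R^{-2}$. There are at most $3L$ of them. At the last scale, $F^\xi$ differs from $1_{\{u>\xi\}}$ by at most $C/R$ in $L^1$, since $u$ is constant on cells. We obtain
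$$\int_{U'}\big(1_{\{u>\xi+\epsilon\}}-F_r^\xi\big)_+\le L^C\Big[yw^{-3}(r+\theta)+w\,|\{u>\xi\}\cap U''|\Big]+C/R. \tag{4.8}$$
Here $w\le L^{-24}$, and $U''\subset U$ is the $L^Cr$-neighbourhood of $U'$.

*Step 1: near constancy.* Let $I$ be a subcube meeting $[-1,1]^3$, and let $2I$ be its concentric double. Take $r=K^{-1/2}$, and let $\rho_I$ be a median of $u$ on $z_I+[0,r]^3$. Since $F_r^{\rho_I}$ is $C/r$-Lipschitz, it is at most $3/4$ on $2I$. Then (4.8) with $w=y^{1/4}$ gives
$$|\{u>\rho_I+\epsilon\}\cap2I|\le L^Cy^{1/4}.$$

*Step 2: a superlinear bound.* Take equally spaced concentric cubes $2I=I_1\supset\dots\supset I_{91}=I$, and put
$$\Theta_n=|\{u>\rho_I+n\epsilon\}\cap I_n| .$$
Now take $r=y^{1/15}\ge\theta$ and $w=r^{1/6}$. On $I_{n+1}$ we have $F_r^{\rho_I+n\epsilon}\le\Theta_1/r^3\le1/2$. So (4.8) gives
$$\Theta_{n+1}\le L^C\big(y^{31/30}+y^{1/90}\Theta_n\big).$$
Iterate this, and apply the same argument to $1-u$. We find
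$$|\{|u-\rho_I|>91\epsilon\}\cap I|\le L^Cy^{31/30}. \tag{4.9}$$

*Step 3: comparison of entropies.* Let $J_I=\{\rho\in[0,1]:|\rho-\rho_I|\le91\epsilon\}$. Put $g_I=\eta''(\rho_I)\chi(\rho_I)$ if $\chi(\rho_I)\ge\sqrt\epsilon$, and $g_I=0$ otherwise. Since $s''=1/\chi$ and $|\eta''|\le C\chi$, in both cases
$$|\eta''-g_Is''|\le C\sqrt\epsilon\quad\text{on }J_I.$$
Let $\eta_I\in C^{1,1}$ agree with $\eta-g_Is$ on $J_I$ and be affine on either side. Its derivative is bounded, so $\|\eta_I\|_R\le CL^{-11}$. The remainder $\eta-g_Is-\eta_I$ and its flux are bounded, and both vanish on $J_I$ for a suitable constant of integration. By (4.9), in the original units,
$$|\Pi^R_\eta(\varphi\phi_I)-g_I\Pi_s^R(\varphi\phi_I)|\le CL^{-11}\mathcal P_I+KL^CR^{2-31\gamma/30}.$$
Sum over $I$, with $g=\sum_Ig_I\phi_I$, and use $K^4L^C=R^{o(1)}$. ∎

### 4.3 Removal of the logarithm

Let $R_1\asymp N^{1/(1+\gamma)}$, and put
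$$\theta_N=R_1/N,\qquad u_N(z)=u^{R_1}(Nz),\qquad\mathcal U'=(-\tfrac12,T+\tfrac12)\times(-3,3)^2.$$

**Theorem 4.6.** *For large $N$ and all $M\ge1$, with $\mathbb P$-probability at least $1-e^{-MN^2}$, the function $u_N$ satisfies (4.7) in $\mathcal U'$ with $y=CM$ and $\theta=\theta_N$.*

*Proof.* For a cube $Q$ of scale $R$ and centre $z$, let $\phi_Q$ be the tensor-product hat function with support $z+[-R,R]^3$. The *children* of $Q$ are the cubes $Q_e$ of scale $R/2$ centred at $z+Re/2$, for $e\in\{-1,0,1\}^3$. Then
$$\phi_Q=\sum_e2^{-|e|_1}\phi_{Q_e}.$$
The *roots* are the cubes of scale $R_1$ for which the support of $\phi_Q$ meets $N\mathcal U'$. There are at most $C(N/R_1)^3$ of them.

Fix a large power of two $R_0$, to be chosen below. A *tree* $\mathcal T$ is obtained by starting from the roots and repeatedly *splitting* some cubes of scale greater than $R_0$, that is, adding their children. The unsplit cubes are its *leaves*. Deciding each split by a fair coin shows that $\sum_{\mathcal T}2^{-|\mathcal T|}\le1$. In the sums below, $R$ and $L$ refer to the scale of $Q$.

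*Step 1: an inequality for all trees.* Fix a tree, and fix $\varphi_Q^\pm\in\mathcal A_0(Q)$ with $\sum_Q(\varphi_Q^++\varphi_Q^-)\le2$. By Propositions 4.1 and 4.2, the variable
$$\sum_{Q\in\mathcal T}\Big[L^{-10}\mathcal P(Q)+\frac1{4C_0}\Pi^R_s(\varphi_Q^+-\varphi_Q^-)-2R^{2-a/2}\Big]$$
is controlled by a function supported in $N\mathcal U$ and bounded by
$$\frac1{2C_0}+C\sum_{R\ge R_0\ \rm dyadic}(\log R)^{-2}.$$
This is at most $1/C_0$ if $R_0$ is large.

Take the supremum over trees and over the nets. By (3.5), this costs at most $R^{2-a/2}$ for each cube. By (3.3), outside an event of probability $e^{-MN^2}$,
$$\sum_{Q\in\mathcal T}L^{-10}\mathcal P(Q)+\frac1{4C_0}\Big|\sum_{Q\in\mathcal T}\Pi_s^R(\varphi_Q)\Big|\le MN^2+C\sum_{Q\in\mathcal T}R^{2-\gamma'} \tag{4.10}$$
for all trees and all $\varphi_Q\in\mathcal A(Q)$ with $\sum_Q|\varphi_Q|\le1$. Here we approximated the positive and negative parts of $\varphi_Q$ as in (3.5), and used $\gamma'<a/2$.

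*Step 2: the stopping tree.* Now split a cube exactly when it is not good and $R>R_0$. The roots contribute at most $CN^3R_1^{-1-\gamma}\le CN^2$ to $\sum R^{2-\gamma'}$. Every other cube has a split parent, and $\mathcal P(Q)>R^{2-\gamma}$ for split cubes. Hence
$$\sum_{\mathcal T}R^{2-\gamma'}\le CN^2+C\sum_{\mathcal T}R^{\gamma-\gamma'}\mathcal P(Q).$$
For large $R_0$, the last sum is absorbed by the left side of (4.10). Fix such an $R_0$. Then
$$\sum_{\mathcal T}L^{-10}\mathcal P(Q)+\sum_{\mathcal T}R^{2-\gamma'}+\Big|\sum_{\mathcal T}\Pi^R_s(\varphi_Q)\Big|\le CMN^2. \tag{4.11}$$

*Step 3: summation.* Give the roots the weight $\pi_Q=1$. Let each split cube pass the weight $2^{-|e|_1}\pi_Q$ to its child $Q_e$, adding the contributions of different parents. Then $0\le\pi_Q\le1$ and
$$\sum_{\rm leaves}\pi_Q\phi_Q=\sum_{\rm roots}\phi_Q\le1.$$
Let $\eta\in\mathcal C$ with $\|\eta\|_{C^3}\le1$. Let $\varphi$ be supported in $N\mathcal U'$, with $|\varphi|\le1$ and $\operatorname{Lip}\varphi\le1/R_1$. Telescoping gives
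$$\Pi^{R_1}_\eta(\varphi)=\sum_{\rm leaves}\pi_Q\Pi_\eta^R(\varphi\phi_Q)+\sum_{\rm split}\pi_Q\big(\Pi^R_\eta-\Pi_\eta^{R/2}\big)(\varphi\phi_Q).$$
A split cube contributes at most $CR^{-a}\mathcal P(Q)$, by the definition of $\mathcal P$. A leaf of scale $R_0$ contributes at most a constant. Every other leaf is good, and Lemma 4.5 replaces its contribution by $\Pi^R_s(\varphi_Q)$, where $\varphi_Q=\pi_Qg_Q\varphi\phi_Q$. These functions belong to $\mathcal A(Q)$ and satisfy $\sum_Q|\varphi_Q|\le1$.

Thus (4.11) gives $|\Pi_\eta^{R_1}(\varphi)|\le CMN^2$. Rescaling by $N$ proves the theorem. ∎

### 4.4 Strong compactness and weak solutions

*Proof of Theorem 2.2, except for the Clausius inequality.* We may assume that $N$ is large. Any initial distribution has density at most $2^{N^2}$ with respect to $\nu$. After adjusting constants, bounds of the form $e^{-MN^2}$ therefore pass from $\mathbb P$ to $\mathbb P_{\mu^N}$. Below, $\alpha>0$ may decrease from line to line.

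Work on the event of Theorem 4.6. Let $u_{N,r}=\int_0^1F_r^\xi\,d\xi$ be the average of $u_N$ over cubes of side $r$. For small $r$, apply Lemma 4.4 with
$$w=(r+\theta_N)^{1/4},\qquad\epsilon=(r+\theta_N)^{1/(8m)},$$
for both $h$ and $-h$, and integrate in $\xi$. On a fixed neighbourhood of $S_T$ we get
$$\|u_{N,r}(\cdot+h)-u_{N,r}\|_{L^1}\le CM(r+\theta_N)^{1/(8m)},\qquad|h|_\infty\le r.$$
The same bound follows for $u_{N,2r}-u_{N,r}$. Also $\|u_N(\cdot+h)-u_N\|_{L^1}\le CN|h|$, because $u_N$ is constant on cells. Summing over the dyadic scales between $N^{-2}$ and $|h|$, we obtain
$$\|u_N(\cdot+h)-u_N\|_{L^1(S_T)}\le C\min\{M(|h|^{2\alpha}+N^{-2\alpha}),\,N|h|\}\le CM|h|^\alpha. \tag{4.12}$$

Next, sum Proposition 3.3(iv) over the roots and apply (3.3). For $k\le R_1^{9/20}$, outside an event of probability $e^{-MN^2}$,
$$\|\rho_{N,k}-u_N\|_{L^1(S_T)}\le C\big(k^{-1}+R_1^{-1/20}+M\theta_N\big).$$
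For larger $k$, the function $\bar\omega_k$ is within $C\ell/k$ of an average of translates of $\bar\omega_\ell$ by at most $k$, where $\ell\asymp R_1^{1/10}$. With (4.12), we get for every $k\le N$, outside an event of probability $2e^{-MN^2}$,
$$\|\rho_{N,k}-u_N\|_{L^1(S_T)}\le CM\big(k^{-1}+(k/N)^\alpha\big). \tag{4.13}$$
This proves (i).

By (4.12) and the Kolmogorov–Riesz theorem, the laws of $u_N$ are tight in $L^1(S_T)$. By (4.13), so are those of $\rho_{N,k_N}$, with the same limit points. For each fixed $\theta>0$, condition (4.7) is closed in $L^1$. Letting $\theta\to0$ and then $M\to\infty$ shows that, almost surely, $\Pi_\eta[\rho]$ is a finite measure for all $\eta\in\mathcal C$.

Finally, apply Dynkin's formula to $N^{-2}\sum_x\varphi(t,x/N)\,\omega_x(Nt)$. The martingale has variance $O(N^{-3})$. By (3.4), summed over the roots, and (3.3), we may replace $\omega$ with $u_N$ and the current with $f(u_N)$ in the time integral. The error vanishes in probability. Strong convergence then gives Definition 2.1 for a countable dense set of test functions, and hence for all. ∎

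*Proof of Proposition 2.3.* Suppose that $e\cdot f\equiv0$ for some $e\ne0$. By Dirichlet's approximation theorem, there is $p\in\mathbb Z^2$ with $|p|_\infty\ge32/\epsilon$ and $\|p\cdot f\|_\infty\le1/(100T)$. Start from the product measure with profile $\frac12(1+\sin2\pi p\cdot x)$.

The mode $N^{-2}\sum_x\omega_x\sin(2\pi p\cdot x/N)$ starts at $\frac14+o(1)$. The replacement of the current just made does not use (H3). It shows that, with high probability, this mode stays above $1/8$ up to time $NT$. The corresponding mode of $\rho_{N,k}$ differs from it by $o(1)$. That of $\rho_{N,\lfloor\epsilon N\rfloor}$ is at most $1/(\epsilon|p|_\infty)+o(1)\le1/32+o(1)$. ∎

## 5 Clausius Inequality

We now prove Proposition 4.1 by following the relative entropy of marginals, and then deduce the Clausius inequality. For a set $\Lambda$ of sites, let $F_\Lambda=\nu(F_t|\omega_\Lambda)$ and $H_t(\Lambda)=E\log F_\Lambda$.

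**Lemma 5.1.** *The functions $h=(h_1,h_2)$ of (H2) satisfy $\chi\hat h'=f$. Hence we may take $q_s=s'f-\hat h$.*

*Proof.* Take the expectation of (H2) under the product measure with chemical potential $s'(\rho)+\epsilon x_k$ at the site $x$. The left side is the expectation of $c_k(e^{\epsilon(\omega_0-\omega_{e_k})}-1)$, which is $\epsilon f_k(\rho)+O(\epsilon^2)$. Translation by $e_k$ raises the chemical potential by $\epsilon$, and translation in the other direction leaves it unchanged. So the right side is $\epsilon\chi(\rho)\hat h_k'(\rho)+O(\epsilon^2)$. ∎

**Lemma 5.2.** *Let $S$ be a set of sites with $x\notin S$, and let $p=E[\omega_x|\omega_S]$. Suppose that $B(x,4\ell)$ contains squares $B\subset S$ and $B'\subset S^c$ of side $\ell$, with $x$ in $B'$ or adjacent to it. Then $E|p-\bar\omega_B|\le C\delta(x)$.*

*Proof.* The function $\varsigma=\operatorname{sign}(p-\bar\omega_B)$ depends only on $\omega_S$. Hence
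$$E|p-\bar\omega_B|=E[\varsigma\,(\omega_x-\bar\omega_{B'})]+E[\varsigma\,(\bar\omega_{B'}-\bar\omega_B)].$$
The second term is $O(\delta(x))$ by Proposition 3.3(ii). For the first, join $x$ to each site of $B'$ by a path of length $O(\ell)$ in $B'\cup\{x\}$. Exchanges along the path leave $\varsigma$ unchanged. So (3.2) gives $|E[\varsigma\nabla_b\omega]|\le2\sqrt{\mathcal D_b}$ for each of its bonds, and we sum along the path. ∎

**Lemma 5.3.** *Let $\Lambda\subset\Lambda'$ be unions of squares of a grid of mesh $r=\lfloor R^{1/5}\rfloor$, contained in a square of side $5R$. Let $\partial\Lambda$ be the set of bonds with exactly one endpoint in $\Lambda$, and let $n_b$ be their outward unit vectors. Then*
$$\Big|H_t(\Lambda')-H_t(\Lambda)-\sum_{x\in\Lambda'\setminus\Lambda}Es(\bar\omega_\ell(x))\Big|\le C\sum_{x\in\Lambda'\setminus\Lambda}\big(\sqrt{\delta(x)}+\ell/r\big), \tag{5.1}$$
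$$\frac d{dt}H_t(\Lambda)+\sum_{b\in\partial\Lambda}E\,q_s(\bar\omega_\ell(x_b))\cdot n_b\le\sum_{b\cap\Lambda\ne\emptyset}\kappa_b+C\sum_{b\in\partial\Lambda}\sqrt{\delta(x_b)}. \tag{5.2}$$

*Proof.* Add the sites of $\Lambda'\setminus\Lambda$ in lexicographic order. Each site $x$ increases the entropy by $Es(p)$, where $p$ is the conditional expectation of $\omega_x$ given the sites already present. Lemma 5.2 applies unless $x$ is within distance $\ell$ of the boundary of its grid square. Since $s$ is bounded and $\frac12$-Hölder, (5.1) follows.

For (5.2), start from
$$\frac d{dt}H_t(\Lambda)=\sum_{b\cap\Lambda\ne\emptyset}E\Big[\tilde c_b\log\frac{F_\Lambda(\omega^b)}{F_\Lambda(\omega)}\Big].$$

*Interior bonds.* For $b\subset\Lambda$, (3.1) bounds the summand by $\kappa_b+E[c_b(F_\Lambda(\omega^b)/F_\Lambda-1)]$. The last expectation equals $E[c_b^*-c_b]$ when $c_b$ depends only on $\omega_\Lambda$. For the other interior bonds, both quantities are $O(\sqrt{\mathcal D_b})$ by (3.2), and so is $E[c_b^*-c_b]$ for $b\in\partial\Lambda$. Now sum (H2) over $\Lambda$ and use Proposition 3.3(ii). Up to the terms on the right of (5.2), the interior bonds contribute at most
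$$\sum_{b\in\partial\Lambda}E\,\hat h(\bar\omega_\ell(x_b))\cdot n_b .$$

*Boundary bonds.* Let $b$ join $x\in\Lambda$ to $y\notin\Lambda$, and write $\delta=\delta(x_b)$. Let $F_\Lambda^x$ be $F_\Lambda$ evaluated with $\omega_x$ flipped. The summand equals $E[\tilde c_b\log(F^x_\Lambda/F_\Lambda)]$. It is at most $\kappa_b+C$ by (3.1), so we may assume $\delta\le1/16$.

Take $S=\Lambda\setminus\{x\}$, and take $p$ and $B$ as in Lemma 5.2. Its proof gives $E|p-\bar\omega_B|\le C\delta$. Let $\rho$ be the projection of $\bar\omega_B$ onto $[\sqrt\delta,1-\sqrt\delta]$, and put $Y=s'(\rho)(1-2\omega_x)$. By (3.1), the summand is at most
$$\kappa_b+E[\tilde c_bY]+E\big[c_b(e^{-Y}F_\Lambda^x/F_\Lambda-1)\big].$$
The expression in parentheses equals $(p-\rho)/(\rho(1-p))$ if $\omega_x=0$, and $(\rho-p)/((1-\rho)p)$ if $\omega_x=1$. Bound $c_b$ by a constant and condition on $\omega_S$. The last expectation is then at most
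$$CE\Big[\frac{(p-\rho)_+}\rho+\frac{(\rho-p)_+}{1-\rho}\Big]\le C\Big(\frac{E|p-\bar\omega_B|}{\sqrt\delta}+\sqrt\delta\Big)\le C\sqrt\delta .$$

In $E[\tilde c_bY]$, replacing $\tilde c_b$ with $c_b$ costs $C\sqrt\delta$, by (3.1). The product $c_bY$ is $-s'(\rho)$ times the outward current. Apply Proposition 3.3(ii), with Lipschitz constant $C/\sqrt\delta$. Since $|f|\le C\chi$, removing the projection costs $C\sqrt\delta$, and
$$E[c_bY]=-E\,(s'f)(\bar\omega_\ell(x_b))\cdot n_b+O(\sqrt\delta).$$
Adding the two contributions and using Lemma 5.1 gives (5.2). ∎

*Proof of Proposition 4.1.* Let $O$ be a finite union of cubes of a space-time grid of mesh $r$, near $Q$. Integrate (5.2) over each time slab. At the ends of the slabs, use (5.1) to compare consecutive sections of $O$ through their intersection. The entropies telescope, and we find
$$E\int_{\partial O}\mathbf q_s(\bar\omega_\ell)\cdot n\le\kappa(O^+)+C\int_{\partial O}\big(\sqrt\delta+\ell/r\big).$$
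Here $O^+$ is the unit neighbourhood of $O$, and spatial integrals mean lattice sums.

Replace $\varphi$ on each grid cube by its value at a corner. Apply the last inequality to the superlevel sets of this step function, integrate over the level, and average over translations of the grid.

By regularity, the jumps of the step function across faces, divided by $r$, equal the partial derivatives of $\varphi$ up to $O(rR^{a-1-7/20})$. Using Proposition 3.3(iii), we obtain
$$E\,\Pi_s[\bar\omega_\ell](\varphi)\le\int\varphi\,d\kappa+CR^{-9a}\mathcal N .$$
The function $\mathbf q_s$ is $\frac12$-Hölder. So Proposition 3.3(iv) and Jensen's inequality allow us to replace $\bar\omega_\ell$ with $u^R$, at a cost $CR^{a-1/40}\mathcal N=CR^{-4a}\mathcal N$. ∎

**Theorem 5.4 (Clausius inequality).** *Under every limit point in Theorem 2.2(ii), $\Pi_s[\rho]\le0$ almost surely.*

*Proof.* Replacing $\mu^N$ with $(1-N^{-1})\mu^N+N^{-1}\nu$ does not change the limit points. We may therefore suppose that its density $F^N$ is positive. Put $\mathbb P_N=F^N(\omega(0))\,\mathbb P$. After time zero, this is the law of the process started from $\mu^N$. For every $\mathbb Q$,
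$$\int_0^{NT}\sum_b\kappa_b\,dt\le H(\mathbb Q|\mathbb P_N),\qquad H(\mathbb Q|\mathbb P)\le H(\mathbb Q|\mathbb P_N)+N^2 .$$

Let $0\le\varphi\le1$ be smooth and compactly supported in $(0,T)\times\mathbb T^2$, with spatial support of diameter less than $1/2$. Put $X=N^2\,\Pi_s[u_N](\varphi)$. Decompose $\varphi(\cdot/N)$ by a smooth partition of unity subordinate to the roots, and apply Propositions 4.1 and 3.1:
$$EX\le H(\mathbb Q|\mathbb P_N)+CR_1^{-4a}\big(N^3/R_1+H(\mathbb Q|\mathbb P)\big)\le2H(\mathbb Q|\mathbb P_N)+o(N^2).$$
The last step uses $4a>\gamma$.

Taking $d\mathbb Q\propto e^{X/2}d\mathbb P_N$ gives $\int e^{X/2}d\mathbb P_N\le e^{o(N^2)}$. Thus $\mathbb P_N(\Pi_s[u_N](\varphi)>\epsilon)\to0$ for every $\epsilon>0$. The functional is continuous in $L^1$, and a countable dense family of such $\varphi$ suffices. This also completes the proof of Theorem 2.2. ∎

## A Appendix

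### A.1 Microscopic estimates

We use Yau's logarithmic Sobolev inequality [21]. Let $\pi$ be the uniform measure on the configurations of a square of side $k$ with a given number of particles. Then every probability density $F$ satisfies
$$\pi(F\log F)\le Ck^2\sum_b\pi\big((\sqrt F(\omega^b)-\sqrt F(\omega))^2\big),$$
where $C$ depends neither on $k$ nor on the number of particles.

*Proof of Proposition 3.3.* (i) The inequality tensorizes. So the mean relative entropy of $\mu_t(\cdot|\mathcal F)$ with respect to $\nu(\cdot|\mathcal F)$ is at most $Ck^2\mathcal D(\bigcup_iB_i)$. The hypothesis gives
$$\log\nu\big(e^{\vartheta(W-\nu(W|\mathcal F))}\,\big|\,\mathcal F\big)\le C\vartheta^2w^2\quad\text{for all }\vartheta\in\mathbb R.$$
Apply the entropy inequality and optimize in $\vartheta$.

(ii) The functions involved are bounded. By (i), we may replace $\mu_t$ on $B(x,8\ell)$ with a mixture of canonical measures, at a cost $C\ell\,\mathcal D(B(x,8\ell))^{1/2}$ times their supremum. Under the canonical measure with density $\rho$, translates of $h$ have mean $\hat h(\rho)+O(\ell^{-2})$. Translates with disjoint supports have covariance $O(\ell^{-2})$. Hence their averages over squares of side $\ell$ are within $C/\ell$ of $\hat h(\rho)$ in $L^2$. Both claims follow.

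(iii) The space-time average of $\mathfrak m_t(B(x,8\ell))$ is at most $C\ell^2\mathfrak m(Q^*)/R^3$. By Jensen's inequality, the average of $\delta$ is at most $CR^{-1/10}(\mathcal N/R^2)^{1/2}$. A second use of Jensen's inequality bounds the average of $\sqrt\delta$.

(iv) Let $k\le k'\le2k$. By Hoeffding's inequality and (i), applied to the larger square,
$$E|\bar\omega_k(x)-\bar\omega_{k'}(x)|\le C/k+C\,\mathcal D(B(x,2k))^{1/2}.$$
Double the scale repeatedly up to $r_1=\lfloor R^{9/20}\rfloor$, and integrate:
$$E\int_Q|\bar\omega_k-\bar\omega_{r_1}|\le CR^3/k+Cr_1R^{3/2}\mathfrak m(Q^*)^{1/2}\le CR^3/k+CR^{19/20}\mathcal N. \tag{A.1}$$

On a cell, the oscillation of $\bar\omega_{r_1}$ is at most $Cr_0/r_1+r_1^{-2}\mathsf J$. Here $\mathsf J$ counts the jumps, during the time interval of the cell, across the boundary of the $r_1$-square based at its corner. Each bond lies on at most $Cr_1/r_0$ such boundaries, and $E\tilde c_b\le C(1+\kappa_b)$. So the expected integral of these oscillations over $Q$ is at most
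$$CR^3r_0/r_1+C(r_0^2/r_1)\,\mathfrak m(Q^*)\le CR^{19/20}\mathcal N .$$

Finally, $u$ is within $C\ell/r_0$ of the cell average of $\bar\omega_\ell$. With (A.1) for $k=\ell$, this gives $E\int_Q|\bar\omega_{r_1}-u|\le CR^{19/20}\mathcal N$. Combining this with (A.1) proves (iv). ∎
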